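\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\ADR}{\mathsf{AD}_{\mathbb{R}}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\GCH}{\mathsf{GCH}}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ran}{\mathrm{ran}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\pmax}{\mathbb{P}_{\mathrm{max}}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
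\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\forces}{\Vdash}
\newcommand{\rest}{\mathord{\upharpoonright}}
\newcommand{\CC}{(\aleph_{\omega+1},\aleph_{\omega})\twoheadrightarrow(\aleph_{1},\aleph_{0})}

\title{Chang's Conjecture for $\aleph_{\omega}$ in forcing extensions of Nairian models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that $\CC$ holds in a forcing extension of a minimal Nairian model. It is therefore consistent relative to a Woodin limit of Woodin cardinals.
\end{abstract}

\section{Introduction}

Larson and Sargsyan \cite{LS} obtained failures of square by forcing over a Chang-type model of determinacy, first with $\pmax$ and then with directed closed partial orders which wellorder the model. Blue, Larson and Sargsyan \cite{BLS1,BLS2} extended this method to the Nairian models, and made square fail everywhere. In this paper we use the method to force Chang's Conjecture for $\aleph_{\omega}$.

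\begin{theorem}\label{weakmain}
If $\ZFC$ is consistent with the existence of a Woodin limit of Woodin cardinals, then it is consistent with each of the following:
\begin{itemize}
\item $\GCH+\CC$;
\item $\MM^{++}(\mathfrak{c})+\CC$.
\end{itemize}
\end{theorem}

The consistency of $\CC$ was proved by Levinski, Magidor and Shelah \cite{LMS}, from a hypothesis stronger than a huge cardinal. Hayut \cite{Hayut} reduced the hypothesis to a $(+\omega+1)$-subcompact cardinal (see also \cite{EH}). As far as we know this was the best upper bound, and it lies beyond superstrong cardinals. The principle refutes approachability and weak square at $\aleph_{\omega}$ \cite{FM}, so it goes beyond the failure of $\square_{\aleph_{\omega}}$ obtained in \cite{BLS2}. That paper asks which natural combinatorial principles give an inner model with a superstrong cardinal. Theorem \ref{weakmain} shows that $\CC$ is not one of them.

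From \cite{LS} comes the idea that the wellordering forcing has a lower bound for every directed set of size $\aleph_{1}$, however that set was found. In \cite{LS} a thread found outside the model can be brought into it because it is definable. In a loosely similar step, we show that certain definable inner models do not collapse a given countable ordinal, and we obtain the directed set by iterating one of these models.

All the inner model theory we need is contained in the results of \cite{BLS2}, of Goldberg and Sargsyan \cite{GS} and of Mohammadpour and Sargsyan \cite{MS} which are quoted below. The iteration argument in Section \ref{stretchsec} is a standard one from the theory of $\pmax$ (see \cite{Woodin,FL}). The use of Baire category to define names follows Woodin's construction of a dense ideal (see \cite{ASTWZ}). The passage between $\aleph_{\omega_{1}}$ and the smaller singular cardinals is by a generic ultrafilter on $\omega_{1}$, as in Silver's theorem \cite{Silver}.

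\subsection{Chang's Conjecture}\label{ccssec}

We use the following form of the principle (see \cite[Section 8]{Kanamori}).

\begin{definition}
The statement $(\nu^{+},\nu)\twoheadrightarrow(\aleph_{1},\aleph_{0})$ says that for every function $F\colon(\nu^{+})^{<\omega}\to\nu$ there is an $A\subseteq\nu^{+}$ of cardinality $\aleph_{1}$ such that $F[A^{<\omega}]$ is countable.
\end{definition}

Assume $\ZFC$, and that $2^{\mu}=\mu^{+}$ for every uncountable cardinal $\mu$. For each countable limit ordinal $j$, fix an increasing sequence $\langle \ell_{j}(n):n<\omega\rangle$ of double successor ordinals, cofinal in $j$, with $\ell_{j}(0)=4$. Let $\bbC_{j}$ be the full support product
\[\prod_{n<\omega}\Col(\aleph_{\ell_{j}(n)},\aleph_{\ell_{j}(n+1)-1}).\]
This partial order is weakly homogeneous and ${<}\omega_{4}$-directed closed. It turns $\aleph_{j}$ into $\aleph_{\omega}$ and $\aleph_{j+1}$ into $\aleph_{\omega+1}$, and it preserves each of $\GCH$ and $\MM^{++}(\mathfrak{c})$.

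\subsection{Nairian models}\label{nmssec}

We write $Y\lesssim Z$ if $Y$ is a surjective image of $Z$, and $\Theta(Z)$ for the supremum of the ordinals $\alpha\lesssim Z$. For an ordinal $\delta$ we let $I_{\delta}=\bigcup_{\beta<\delta}\beta^{\omega}$.

Assume $\ADR$ + $V=L(\cP(\bbR))$ + ``$\Theta$ is regular'' + Hod Pair Capturing. A \emph{Nairian model} is a model of $\ZF$ of the form $V_{\xi}\cap\HOD_{I_{\xi}}$. The \emph{minimal} ones are defined in \cite[Definition 1.1]{BLS2}. These hypotheses, together with the existence of a minimal Nairian model, are consistent relative to a Woodin limit of Woodin cardinals (see \cite{BLS2,GS,MS}).

We fix a minimal Nairian model $N$, and work in $N$ unless we say otherwise. Let $\kappa_{0}=\Theta$, let $\kappa_{\alpha+1}=\Theta(\kappa_{\alpha}^{\omega})$, and take suprema at limits. The following statements hold in $N$.

\begin{enumerate}
\item[(N1)] $\ADR$ and $\DC$ hold. In particular every set of reals is Suslin and has the property of Baire.
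\item[(N2)] Each $\kappa_{\alpha+1}$ is regular, and $\cP(\kappa_{\alpha}^{\omega})\lesssim\kappa_{\alpha+1}^{\omega}$ by a map which is defined uniformly in $\alpha$ \cite[Theorem 1.3]{BLS2}.
\item[(N3)] For every set $Z$ there is a unique normal fine measure $\mu_{Z}$ on $\cP_{\omega_{1}}(Z)$ \cite{BLS2,GS}.
\item[(N4)] For every infinite $\alpha$, $\Theta(V_{\alpha})$ is measurable, and there is no $\Theta(V_{\alpha})$-sequence of distinct subsets of $V_{\alpha}$ \cite{GS}.
\end{enumerate}

The phrase ``almost all $\sigma\subseteq Z$'' refers to $\mu_{Z}$. Normality means that if $\emptyset\neq F(\sigma)\subseteq\sigma$ for almost all $\sigma$, then some $x$ is in $F(\sigma)$ for almost all $\sigma$. By uniqueness, a surjection from $Z$ to $Z'$ carries $\mu_{Z}$ to $\mu_{Z'}$, and so does the map $\sigma\mapsto\sigma\cap Z'$ if $Z'\subseteq Z$.

The next theorem is the uniformization property which gives {\L}o\'s's theorem for the generic ultrapowers of \cite{MS}. We need it only for $\alpha=\omega_{1}+1$.

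\begin{theorem}[Mohammadpour-Sargsyan \cite{MS}]\label{msthrm}
Let $\alpha$ be a successor ordinal, let $Z=\kappa_{\alpha}^{\omega}$ and let $R$ be a relation with domain $Z^{\omega}$. Then there are a $t\in Z^{<\omega}$ and a function $F$ on $Z^{\omega}$ such that, for almost all $\sigma\subseteq Z$, $(f,F(f))\in R$ for comeager many $f\in\sigma^{\omega}$ extending $t$.
\end{theorem}

We also need the hierarchy $\langle\sH_{\beta}\rangle$ of \cite{BLS2}, in the notation of \cite{MS}. Let $\mathcal{H}_{Z}$ be the set of $x$ with $\mathrm{tc}(\{x\})\lesssim Z$. Then $\sH_{0}=\mathcal{H}_{\bbR}$, and unions are taken at limits. The set $\sH_{\beta+1}$ is $\mathcal{H}_{\cP(\sH_{\beta})}$ if $\beta$ is a nonzero limit ordinal, and $\mathcal{H}_{\sH_{\beta}}$ otherwise. We let $\eta_{\beta}$ be the ordinal height of $\sH_{\beta}$. These sets are always computed in $N$. We put
\[X=\sH_{\omega_{1}}.\]

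\begin{lemma}\label{sizelem}
The sets $X$, $V_{\omega_{1}}$ and $\kappa_{\omega_{1}}^{\omega}$ are surjective images of one another.
\end{lemma}

\begin{proof}
We argue by recursion on $\beta<\omega_{1}$. We have $V_{\beta}\subseteq\sH_{\beta}$, and (N2) gives a surjection from $\kappa_{\beta}^{\omega}$ to $V_{\beta}$. Codes for transitive closures give a surjection from some $V_{\beta'}$, with $\beta'$ countable, to $\sH_{\beta}$. Prewellorderings give one from some such $V_{\beta'}$ to $\kappa_{\beta}^{\omega}$. No choices are made in defining these maps, so they can be combined.
\end{proof}

\subsection{Forcing Choice}\label{acssec}

Let $\bbP_{0}$ be either $\pmax$ or $\Col(\omega_{1},\bbR)$, and let $G\subseteq\bbP_{0}$ be $N$-generic. In $N[G]$, let $\bbQ$ be the full support class iteration from \cite{BLS2}. At each nonlimit stage $\beta$ it forces with $\Col(\eta_{\beta},\sH_{\beta})$. If $\beta=j+1$ for a nonzero limit ordinal $j$, this is preceded by $\Col(\upsilon_{j},\cP(\sH_{j})^{N})$, where $\upsilon_{j}$ is the successor of $\eta_{j}$ at that point. We write $\bbB_{j}$ for the initial segment of $\bbQ$ which ends with the latter forcing.

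Let $H\subseteq\bbQ$ be $N[G]$-generic, let $H^{j}$ be its restriction to $\bbB_{j}$ and let $W=N[G][H]$. We use the following facts from \cite[Theorem 8.7]{BLS2} and its proof (see also \cite[Section 2.4]{MS}). In them, $j$ is a nonzero limit ordinal.

\begin{enumerate}
\item[(F1)] $W$ satisfies $\ZFC$, and $2^{\mu}=\mu^{+}$ for all uncountable $\mu$. It satisfies $\MM^{++}(\mathfrak{c})$ if $\bbP_{0}$ is $\pmax$, and $\GCH$ otherwise.
\item[(F2)] In $W$, $|\sH_{j}|=\eta_{j}=\aleph_{j}$ and $\upsilon_{j}=\aleph_{j+1}<\eta_{j+1}$.
\item[(F3)] $\bbQ$ and its initial segments are ${<}\omega_{2}$-directed closed in $N[G]$, and they add no $\omega_{1}$-sequences of elements of $N[G]$.
\item[(F4)] If $\beta<j$, then each subset of $\sH_{\beta}$ in $W$ is added by the first $\beta'$ stages of $\bbQ$, for some $\beta'<j$. Each subset of $\upsilon_{j}$ in $W$ is in $N[G][H^{j}]$.
\end{enumerate}

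We can now state our main theorem, of which Theorem \ref{weakmain} is an immediate consequence.

\begin{theorem}\label{mainthrm}
In $W$ there is a countable limit ordinal $j$ such that $\bbC_{j}$ forces $\CC$.
\end{theorem}

For the rest of the paper we keep $N$, $X$, $\bbP_{0}$, $G$, $H$ and $W$ fixed, and $j$ ranges over the nonzero countable limit ordinals.

\section{Stretching directed sets}\label{stretchsec}

Theorem \ref{stretchthrm} below produces an uncountable set of reals from a countable one which looks uncountable in a suitable inner model. Given this theorem, the proof of Theorem \ref{mainthrm} comes down to the following four facts, which we put together in Section \ref{proofsec}.
\begin{itemize}
\item The relevant conditions and ordinals are coded by $\omega$-sequences from $\sH_{j}$ (Lemma \ref{codelem}). Those with entries in a given countable set are therefore coded by reals.
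\item Trees for the resulting sets of reals can be chosen as a function of a generic enumeration of a countable subset of $X$ (Lemma \ref{treelem}).
\item Such trees can be put into an inner model with a Woodin cardinal without collapsing the copy of $\aleph_{\omega_{1}+1}^{W}$ in a countable hull (Lemma \ref{fulllem}).
\item This ordinal also survives forcing with an ultraproduct of the partial orders $\bbC_{j}$ (Lemma \ref{preslem}).
\end{itemize}

A \emph{tree pair} for a set of reals $A$ is a pair of trees on $\omega\times\mathrm{Ord}$ which project to $A$ and its complement. We identify tuples of reals with reals in the usual way.

\begin{definition}
Let $\sqsubseteq$ and $\#$ be binary relations on $\omega^{\omega}$, and let $R$ be a relation between reals and finite sequences of reals. A \emph{Chang pair} for $(\sqsubseteq,\#,R)$ is a pair $(\cD,\cO)$ of sets of reals such that
\begin{itemize}
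\item any two members of $\cD$ have a common $\sqsubseteq$-lower bound in $\cD$;
\item $y\mathrel{\#}y'$ for all distinct $y,y'\in\cO$;
\item for each $\vec{y}\in\cO^{<\omega}$ there is a $y\in\cD$ such that $R(y,\vec{y})$.
\end{itemize}
\end{definition}

\begin{theorem}\label{stretchthrm}
Suppose that $Z$ is an inner model of $N$ satisfying $\ZFC$, and that
\begin{itemize}
\item $Z$ contains tree pairs for $\sqsubseteq$, $\#$ and $R$;
\item some $\delta<\omega_{1}^{N}$ is a Woodin cardinal in $Z$;
\item $Z$ contains a Chang pair $(\cD,\cO)$ such that $|\cO|=\aleph_{1}$ in $Z$.
\end{itemize}
Then in every $\bbP_{0}$-extension of $N$ there is a Chang pair $(\cD_{\infty},\cO_{\infty})$ with $|\cD_{\infty}|\leq\aleph_{1}$ and $|\cO_{\infty}|=\aleph_{1}$.
\end{theorem}

\begin{proof}
By $\AD$, $\cP(\delta)^{Z}$ is countable, so $N$ contains a $Z$-generic filter for $\Col(\omega_{1},{<}\delta)^{Z}$. Let $Z_{0}$ be the resulting extension. It has the same $\omega_{1}$ as $Z$, and its nonstationary ideal on $\omega_{1}$ is precipitous \cite[Theorem 2.61]{Woodin}.

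A $\bbP_{0}$-extension of $N$ has no new reals, and its reals are wellordered. So we can form in it an iteration $\langle Z_{\alpha},k_{\alpha\beta}:\alpha\leq\beta<\omega_{1}\rangle$ of $Z_{0}$ by generic ultrapowers for this ideal. Since $Z_{0}$ contains all the countable ordinals, each $Z_{\alpha}$ is wellfounded \cite[Section 3.1]{Woodin}.

Let $(T,T')$ be one of the three tree pairs. Then $p[T]\subseteq p[k_{0\alpha}(T)]$ and $p[T']\subseteq p[k_{0\alpha}(T')]$. The projections of $k_{0\alpha}(T)$ and $k_{0\alpha}(T')$ are disjoint, by elementarity and the absoluteness of wellfoundedness. Hence $p[k_{0\alpha}(T)]=p[T]$. It follows that
\[(\cD_{\alpha},\cO_{\alpha})=k_{0\alpha}(\cD,\cO)\]
is a Chang pair for the original relations.

The sets $\cD_{\alpha}$ and $\cO_{\alpha}$ are countable, and they increase with $\alpha$ because the embeddings fix reals. Since $\cO_{\alpha}$ has size $\aleph_{1}$ in $Z_{\alpha}$, it is a proper subset of $\cO_{\alpha+1}$. We can therefore take $\cD_{\infty}=\bigcup_{\alpha}\cD_{\alpha}$ and $\cO_{\infty}=\bigcup_{\alpha}\cO_{\alpha}$.
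\end{proof}

\section{Coding a counterexample}

None of our forcings adds $\omega$-sequences of elements of $N$, so $\sH_{j}^{\omega}$ is the same in $N$, $N[G]$ and $W$. It is a subset of $X$.

\begin{lemma}\label{codelem}
Suppose that Theorem \ref{mainthrm} fails. Then there is a sequence $\langle\bbE_{j},\pi_{j},\rho_{j},\dot{F}_{j}\rangle_{j}$ in $N[G]$ such that the following hold in $N[G]$, for each $j$.
\begin{enumerate}
\item[(a)] $\bbE_{j}$ is a partial order in which every directed set of size at most $\aleph_{1}$ has a lower bound.
\item[(b)] $\pi_{j}$ maps $\sH_{j}^{\omega}$ onto a dense subset of $\bbE_{j}$, and $\rho_{j}$ maps $\sH_{j}^{\omega}$ onto $\upsilon_{j}$.
\item[(c)] $\dot{F}_{j}$ is an $\bbE_{j}$-name for a function from $\upsilon_{j}^{<\omega}$ to $\eta_{j}$. If $A\subseteq\upsilon_{j}$ has size $\aleph_{1}$ and $B$ is countable, then no condition forces that $\dot{F}_{j}[A^{<\omega}]\subseteq B$.
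\end{enumerate}
Furthermore, in $W$ there are partial functions $k_{j}$ from $\sH_{j}^{\omega}$ to $\bbC_{j}$ with the following properties.
\begin{enumerate}
\item[(d)] If $D\in N[G]$ is a dense open subset of $\bbE_{j}$, then $\{k_{j}(a):\pi_{j}(a)\in D\}$ is dense in $\bbC_{j}$.
\item[(e)] If $a,a'\in\dom(k_{j})$, then $\{k_{j}(a''):\pi_{j}(a'')\leq\pi_{j}(a),\pi_{j}(a')\}$ is dense below each common extension of $k_{j}(a)$ and $k_{j}(a')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $j$. By homogeneity, $\bbC_{j}$ forces over $W$ that Chang's Conjecture fails. Let $F_{j}\in W$ be a nice $\bbC_{j}$-name for a counterexample. It is coded by a subset of $\upsilon_{j}$, so it is in $N[G][H^{j}]$, by (F4). Let $\bbE_{j}$ be the part of $\bbB_{j}*\dot{\bbC}_{j}$ below $(b_{j},1)$, where $b_{j}\in H^{j}$ forces the properties of $F_{j}$ and $\bbC_{j}$ that we use, as well as the relevant instances of (F2) and (F4). Let $\dot{F}_{j}$ be the $\bbE_{j}$-name given by $F_{j}$. Then (a) and (c) hold.

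Since $\upsilon_{j}<\eta_{j+1}$, we have $\upsilon_{j}\lesssim\cP(\sH_{j})$ in $N$. Each subset of $\sH_{j}$ in $N$ is the union of countably many members of $\sH_{j}$. This gives $\rho_{j}$.

For $\pi_{j}$, let $\bbQ_{j}$ consist of the first $j$ stages of $\bbQ$. Using nice names, we have that $\bbP_{0}*\bbQ_{\beta}$ is in $\sH_{j}$ for each $\beta<j$. So a condition in $\bbQ_{j}$ is described by a countable sequence from $\sH_{j}$.

The rest of a condition in $\bbE_{j}$ is a name for a member of $\Col(\upsilon_{j},\cP(\sH_{j})^{N})\times\bbC_{j}$. In the $\bbQ_{j}$-extension, where $\upsilon_{j}=\eta_{j}^{+}$, such a member is coded by a set $x\subseteq\sH_{j}$. By (F4), each $x\cap\sH_{\beta}$ with $\beta<j$ is the realization of a name in $\sH_{j}$. Since $\bbQ_{j}$ is countably closed, densely many of its conditions determine such names for all $\beta<j$ at once. Thus densely many conditions in $\bbE_{j}$ are described by countable sequences from $\sH_{j}$. This gives $\pi_{j}$.

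We make these choices for all $j$ in $W$. By (F3) the resulting sequence is in $N[G]$. Finally, if $\pi_{j}(a)=(b,\dot{c})$ and $b\in H^{j}$, we let $k_{j}(a)$ be the realization of $\dot{c}$ by $H^{j}$. Items (d) and (e) follow from the genericity of $H^{j}$ and the density of the range of $\pi_{j}$.
\end{proof}

\section{Choosing trees}

Theorem \ref{msthrm} concerns enumerations of subsets of $\kappa^{\omega}$, where $\kappa=\kappa_{\omega_{1}+1}$. We need a version for enumerations of subsets of the smaller set $X$. By Lemma \ref{sizelem}, $\kappa=\Theta(X)=\Theta(V_{\omega_{1}})$. Since $X^{\omega}\subseteq X$, we have $I_{\delta}\lesssim X$ for each $\delta<\kappa$. Since $\kappa$ is regular, $\kappa^{\omega}=I_{\kappa}$.

\begin{lemma}\label{reflectlem}
If $B\in\mu_{\kappa^{\omega}}$, then $B\cap\cP_{\omega_{1}}(I_{\delta})\in\mu_{I_{\delta}}$ for cofinally many $\delta<\kappa$.
\end{lemma}

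\begin{proof}
By (N4) and $\DC$ there is a normal measure $u$ on $\kappa$. Let $\mu'$ be the collection of sets $B$ for which $B\cap\cP_{\omega_{1}}(I_{\delta})\in\mu_{I_{\delta}}$ for $u$-almost all $\delta$. This is a fine countably complete ultrafilter. By (N3) it is enough to see that it is normal.

Suppose that $\emptyset\neq F(\sigma)\subseteq\sigma$ for all nonempty $\sigma$. For each infinite limit $\delta<\kappa$, let $C_{\delta}$ be the set of $x$ which are in $F(\sigma)$ for almost all $\sigma\subseteq I_{\delta}$. Then $C_{\delta}$ is a nonempty subset of $I_{\delta}$. By the normality of $u$, there is a $\beta<\kappa$ such that $C_{\delta}\cap I_{\beta}\neq\emptyset$ for $u$-almost all $\delta$. Since $I_{\beta}\lesssim V_{\omega_{1}}$, (N4) implies that the function $\delta\mapsto C_{\delta}\cap I_{\beta}$ takes fewer than $\kappa$ many values. So it is constant on a set in $u$. Any member of the constant value is in $F(\sigma)$ for $\mu'$-almost all $\sigma$.
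\end{proof}

\begin{lemma}\label{treelem}
Let $h\mapsto A_{h}$ be a function from $X^{\omega}$ to $\cP(\omega^{\omega})$. Then there is a function $h\mapsto T_{h}$ such that, for almost all $\sigma\subseteq X$, $T_{h}$ is a tree pair for $A_{h}$ for comeager many $h\in\sigma^{\omega}$.
\end{lemma}

\begin{proof}
By Lemma \ref{sizelem} there is a function $v\colon\kappa^{\omega}\to X$ which maps some $I_{\delta_{0}}$, $\delta_{0}<\kappa$, onto $X$. For $f\in(\kappa^{\omega})^{\omega}$, let
\[A'_{f}=\{(w,y)\in\omega^{\omega}\times\omega^{\omega}:y\in A_{v\circ f\circ w}\}.\]
Each $A'_{f}$ has a tree pair, by (N1). By Theorem \ref{msthrm} there are $t$ and $F$ such that the following set $B$ is in $\mu_{\kappa^{\omega}}$. It consists of those $\sigma'$ for which $F(f)$ is a tree pair for $A'_{f}$, for comeager many $f\in(\sigma')^{\omega}$ extending $t$.

Applying Lemma \ref{reflectlem}, fix $\delta>\delta_{0}$ such that $t\in I_{\delta}^{<\omega}$ and $B\cap\cP_{\omega_{1}}(I_{\delta})\in\mu_{I_{\delta}}$. Fix a surjection $e\colon X\to I_{\delta}$. For almost all $\sigma\subseteq X$ we have $e[\sigma]\in B$, $\ran(t)\subseteq e[\sigma]$ and $\sigma\subseteq v[e[\sigma]]$.

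Fix such a $\sigma$. The map $h\mapsto e\circ h$ from $\sigma^{\omega}$ to $e[\sigma]^{\omega}$ is continuous and open. So comeager many $h\in\sigma^{\omega}$ are onto $\sigma$ and are such that $F(f)$ is a tree pair for $A'_{f}$, where $f=t^{\frown}(e\circ h)$. For such an $h$, let $w(n)$ be the least $m$ such that $v(f(m))=h(n)$. Then $A_{h}$ is the section of $A'_{f}$ at $w$. We let $T_{h}$ be the pair of sections at $w$ of the trees in $F(f)$. This definition does not mention $\sigma$.
\end{proof}

\section{Inner models with a Woodin cardinal}\label{fullsec}

Let $\bbS$ be a partial order, let $\lambda$ be an ordinal and let $\theta$ be large enough that $V_{\theta}$ contains $\bbS$ and $\lambda$ and reflects the statements that we use. Almost all $\sigma\subseteq V_{\theta}$ are elementary submodels of $V_{\theta}$ containing $\bbS$ and $\lambda$. For such a $\sigma$, let $N_{\sigma}$ be its transitive collapse and let $\varepsilon_{\sigma}$ be the ordertype of $\sigma\cap\lambda$. The $\sigma$-generic filters on $\bbS\cap\sigma$ form a Polish space, with basic open sets $[s]=\{\gamma:s\in\gamma\}$. We write $N_{\sigma}[\gamma]$ for the extension of $N_{\sigma}$ by the collapse of $\gamma$.

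\begin{lemma}\label{fulllem}
Suppose that a set of ordinals $S(\sigma,\gamma)$ is assigned to each such $\sigma$ and $\gamma$. Then for almost all $\sigma$, and comeager many $\gamma$, there is an inner model $\cN$ of $\ZFC$ such that
\begin{itemize}
\item $S(\sigma,\gamma)\in\cN$;
\item some ordinal in the interval $(\varepsilon_{\sigma},\omega_{1})$ is a Woodin cardinal in $\cN$;
\item $\cP(\varepsilon_{\sigma})\cap\cN\subseteq N_{\sigma}[\gamma]$.
\end{itemize}
\end{lemma}

\begin{proof}
Given a set of ordinals $S$ and a real $x$, let $\cN_{x}=\HOD_{S}^{L[S,x]}$. Woodin has shown, from $\AD+\DC$, that $\omega_{2}^{L[S,x]}$ is a Woodin cardinal in $\cN_{x}$ for a Turing cone of $x$ \cite[Theorem 5.40]{KW}. This ordinal is countable, and on a cone it is above any given countable $\varepsilon$.

List the subsets of $\varepsilon$ in $\cN_{x}$ in the canonical order of $\cN_{x}$. The list is countable, and depends only on the Turing degree of $x$. For each $\zeta<\omega_{1}$, Turing Determinacy implies that either the list has no $\zeta$th entry on a cone, or its $\zeta$th entry is constant on a cone. The second case cannot hold for every $\zeta$, as there is no $\omega_{1}$-sequence of distinct subsets of $\varepsilon$. So the whole list is constant on a cone. Call its constant value $P(S,\varepsilon)$.

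It suffices to show that, for almost all $\sigma$ and comeager many $\gamma$, each entry of $P(S(\sigma,\gamma),\varepsilon_{\sigma})$ is in $N_{\sigma}[\gamma]$. Suppose not. By the Baire property and normality there is an $s\in\bbS$ such that, for almost all $\sigma$ and comeager many $\gamma\in[s]$, some entry is missing from $N_{\sigma}[\gamma]$. Let $a(\sigma,\gamma)$ be the subset of $\sigma\cap\lambda$ which collapses to the first missing entry.

Given $t\leq s$ and $\alpha<\lambda$, say that $t$ \emph{accepts} $\alpha$ if, for almost all $\sigma$, $\alpha\in a(\sigma,\gamma)$ for comeager many $\gamma\in[t]$. Define \emph{rejects} in the same way, with $\notin$ in place of $\in$. By the Baire property and normality again, the conditions which accept or reject a given $\alpha$ are dense below $s$. Let
\[\dot{a}=\{(\check{\alpha},t):t\text{ accepts }\alpha\}.\]
Almost all $\sigma$ contain $\dot{a}$ and the two relations just defined. By normality, almost all $\sigma$ also satisfy the corresponding statement about comeager many $\gamma\in[t]$, for all $t,\alpha\in\sigma$ such that $t$ accepts or rejects $\alpha$. For such a $\sigma$, and comeager many $\gamma\in[s]$, the collapse of $a(\sigma,\gamma)$ is the realization of the collapse of $\dot{a}$. It is therefore in $N_{\sigma}[\gamma]$, giving a contradiction.
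\end{proof}

\section{Ultraproducts of collapses}

Let $\nu=\aleph_{\omega_{1}}^{W}$ and $\lambda=(\nu^{+})^{W}$. A \emph{$W$-normal ultrafilter} is an ultrafilter $U$ on $\cP(\omega_{1})^{W}$ which contains the cobounded sets, such that each regressive function in $W$ is constant on a member of $U$. Given such a $U$, let $\bbC^{U}$ be the set $(\prod_{j}\bbC_{j})^{W}$, ordered by setting $c'\leq c$ if $\{j:c'(j)\leq c(j)\}\in U$. This set has cardinality $\lambda$.

\begin{lemma}\label{preslem}
If $h$ is $W$-generic for $\Col(\omega,\nu)$ and $U\in W[h]$ is a $W$-normal ultrafilter, then forcing with $\bbC^{U}$ over $W[h]$ preserves $\omega_{1}^{W[h]}=\lambda$.
\end{lemma}

\begin{proof}
We work in $W$. Suppose that $a_{0}$ forces that $\dot{U}$ is $W$-normal, and that $(a_{0},c_{0})$ forces that $\dot{d}$ is a function from $\omega$ to $\lambda$. We find an extension of $(a_{0},c_{0})$ which bounds the range of $\dot{d}$.

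Let $L_{n,\beta}=\{j:\ell_{j}(n)=\beta+1\}$. A \emph{task of level} $\beta$ is a tuple $(a,m,n,r)$ such that $a\leq a_{0}$ is in $\Col(\omega,\aleph_{\beta})$, $m,n<\omega$, $L_{n,\beta}\neq\emptyset$ and $r\in\prod_{j\in L_{n,\beta}}(\bbC_{j}\rest n)$. If there is such a task then $\beta$ is a successor ordinal greater than $2$. So there are at most $\aleph_{\beta}$ many tasks of level $\beta$.

We wellorder all the tasks and build a coordinatewise descending sequence of members of $\prod_{j}\bbC_{j}$, starting with $c_{0}$ and taking coordinatewise unions at limits. Suppose that $c$ is the current member, and that the next task is $(a,m,n,r)$, of level $\beta$. An \emph{answer} is a triple $(a',c',\alpha')$ such that
\begin{itemize}
\item $a'\leq a$, and $a'$ forces that $L_{n,\beta}\in\dot{U}$;
\item for all $j\in L_{n,\beta}$, $c'(j)\rest n=r(j)$ and $c'(j)\rest[n,\omega)\leq c(j)\rest[n,\omega)$;
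\item $(a',c')$ forces that $\dot{d}(m)=\alpha'$.
\end{itemize}
If there is an answer we choose one, record $\alpha'$, and replace $c(j)\rest[n,\omega)$ with $c'(j)\rest[n,\omega)$ for each $j\in L_{n,\beta}$. Otherwise we do nothing.

The $k$th coordinate of $c(j)$ is changed only by tasks of level less than $\ell_{j}(k)$. There are fewer than $\aleph_{\ell_{j}(k)}$ of these, so the unions at limit stages are conditions. Let $c_{1}$ be the final condition, and let $Y$ be the set of recorded ordinals. Then $|Y|\leq\nu$, so $Y$ is bounded in $\lambda$.

Suppose that $(a,c)\leq(a_{0},c_{1})$ forces that $\dot{d}(m)=\alpha$. We may assume that $c(j)\leq c_{1}(j)$ for every $j$. By the normality of $\dot{U}$, there are $a^{*}\leq a$, $n$ and $\beta$ such that $a\in\Col(\omega,\aleph_{\beta})$ and $a^{*}$ forces that $L_{n,\beta}\in\dot{U}$. The task $(a,m,n,\langle c(j)\rest n:j\in L_{n,\beta}\rangle)$ had the answer $(a^{*},c,\alpha)$ when it was considered. So some answer $(a',c',\alpha')$ was chosen. Then $(a',c)$ extends both $(a,c)$ and $(a',c')$, so $\alpha=\alpha'\in Y$. Thus $(a_{0},c_{1})$ forces that the range of $\dot{d}$ is contained in $Y$.
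\end{proof}

\section{Proof of the main theorem}\label{proofsec}

Suppose that Theorem \ref{mainthrm} fails, and fix objects as in Lemma \ref{codelem}. In $W$, each subset of $\nu$ is determined by its intersections with the cardinals $\aleph_{j}$, and $2^{\aleph_{j}}=\upsilon_{j}$. So there are functions $o_{\alpha}\in\prod_{j}\sH_{j}^{\omega}$, for $\alpha<\lambda$, such that whenever $\alpha\neq\alpha'$,
\[\rho_{j}(o_{\alpha}(j))\neq\rho_{j}(o_{\alpha'}(j))\]
for all sufficiently large $j$. Note that $|X|=\nu$ in $W$. It follows that $H(\lambda)^{W}$ contains $X$, $G$ and every $\omega_{1}$-sequence of subsets of $X$ in $W$.

Let $\bbP$ be a set-sized initial segment of $\bbP_{0}*\bbQ$ which adds all the subsets of $\lambda$ in $W$. Let $\bbS$ be the part of $\bbP\times\Col(\omega,X)$ below a condition which forces the following statements, for suitable names.
\begin{enumerate}
\item[(S1)] In the $\bbP$-extension, (F3), the conclusions of Lemma \ref{codelem} and the statements in the previous paragraph hold.
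\item[(S2)] $\dot{c}$ is a subset of $\lambda$ which codes the $H(\lambda)$ of the $\bbP$-extension, the sequence $\langle o_{\alpha}:\alpha<\lambda\rangle$ and the generic enumeration of $X$.
\item[(S3)] $\lambda=\omega_{1}$, and the conclusion of Lemma \ref{preslem} holds, with the $\bbP$-extension in place of $W$.
\end{enumerate}
Statement (S3) can be forced because it concerns only subsets of $\lambda$. We take the name $\langle\dot{\bbE}_{j},\dot{\pi}_{j},\dot{\rho}_{j},\dot{F}_{j}\rangle_{j}$ to be a $\bbP_{0}$-name. We may assume that the first coordinate $p_{0}$ of our condition forces items (a)--(c) of Lemma \ref{codelem} for all $j$.

\subsection{The sets of reals}

We return to $N$. Let $h\in X^{\omega}$ be such that $i=\ran(h)\cap\omega_{1}$ is a nonzero limit ordinal. Given $z\in\bbP_{0}$ and $n<\omega$, let $\val(z,n)$ be $x$ if $h(n)$ is a $\bbP_{0}$-name, $x\in\sH_{i}$ and $z\forces h(n)(i)=\check{x}$. If there is no such $x$, let $\val(z,n)=\emptyset$. For $y\in\omega^{\omega}$, let
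\[y^{z}=\langle\val(z,y(n)):n<\omega\rangle\in\sH_{i}^{\omega}.\]
We identify conditions in $\bbP_{0}$ with reals, and let $A_{h}$ be a set of reals coding the following five relations.
\begin{itemize}
\item $R_{0}(z,e)$: $e\subseteq\omega$, $z\leq h(n)$ for all $n\in e$, and $z\in D_{i}$ whenever $\langle D_{j}\rangle_{j}\in\ran(h)$ is a sequence of dense open subsets of $\bbP_{0}$.
\item $R_{1}(z,n)$: $h(n)$ is a $\bbP_{0}$-name and $z\forces i\in h(n)$.
\item $R_{2}(z,y,y')$: $z\forces\dot{\pi}_{i}(y^{z})\leq\dot{\pi}_{i}(y'^{z})$.
\item $R_{3}(z,y,y')$: $z\forces\dot{\rho}_{i}(y^{z})\neq\dot{\rho}_{i}(y'^{z})$.
\item $R_{4}(z,y,\langle y_{1},\ldots,y_{k}\rangle)$: for some $n$, $z$ forces that
\[\dot{\pi}_{i}(y^{z})\forces_{\dot{\bbE}_{i}}\dot{F}_{i}(\dot{\rho}_{i}(y_{1}^{z}),\ldots,\dot{\rho}_{i}(y_{k}^{z}))=\val(z,n).\]
\end{itemize}
For all other $h$, let $A_{h}=\emptyset$. Let $h\mapsto T_{h}$ be given by Lemma \ref{treelem}.

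Let $\sigma$ and $\gamma$ be as in Section \ref{fullsec}, with our names in $\sigma$. Then $\gamma$ gives a filter $g\subseteq\bbP_{0}\cap\sigma$, an enumeration $h$ of $\sigma\cap X$ and a set $c\subseteq\varepsilon_{\sigma}$, the realization of the collapse of $\dot{c}$. Let $S(\sigma,\gamma)$ be a set of ordinals which canonically codes $T_{h}$ and $c$.

For almost all $\sigma$, $T_{h}$ is a tree pair for $A_{h}$ for comeager many $\gamma$. So we can fix $\sigma$ and $\gamma$ for which this holds and for which there is a model $\cN$ as in Lemma \ref{fulllem}. Let $\varepsilon=\varepsilon_{\sigma}$, and note that $i=\sigma\cap\omega_{1}$.

We use a bar for the version of an object in $N_{\sigma}[\gamma]$, and let $\bar{W}$ be the $\bar{\bbP}$-extension of $N_{\sigma}$. Then $\omega_{1}^{\bar{W}}=i$ and $\bar{\lambda}=\varepsilon$. By (S2), $\cN$ contains $H(\varepsilon)^{\bar{W}}$, $\langle\bar{o}_{\alpha}:\alpha<\varepsilon\rangle$ and $\bar{h}$. Since $\cP(\varepsilon)\cap\cN\subseteq N_{\sigma}[\gamma]$, (S3) implies that $\varepsilon=\omega_{1}^{\cN}$.

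\subsection{The ultrafilter}

The set $e=\{n:h(n)\in g\}$ is in $\cN$. Since $\bbP_{0}$ is countably closed, there is a $z$ such that $R_{0}(z,e)$ holds. Since $T_{h}\in\cN$, there is such a $z$ in $\cN$, and we fix one. It extends every member of $g$, including $p_{0}$.

Every $\omega_{1}$-sequence of dense open subsets of $\bbP_{0}$ is in $X$. So $z$ decides $\tau(i)$ whenever $\tau\in\sigma$ is a $\bbP_{0}$-name for a function from $\omega_{1}$ to $N$. Suppose that $f\in\bar{W}$ is a function from $i$ to $N_{\sigma}$. By (S1), $f=\bar{\tau}_{\bar{g}}$ for some such $\tau$. We let $f^{*}$ be the value that $z$ gives to $\tau(i)$. This does not depend on the choice of $\tau$.

Let $U$ be the set of all $\bar{\tau}_{\bar{g}}$, where $\tau\in\sigma\cap X$ is a $\bbP_{0}$-name for a subset of $\omega_{1}$ and $z\forces i\in\tau$. Then $U$ is a $\bar{W}$-normal ultrafilter. For any formula $\varphi$, and any $\bbP_{0}$-names $\tau_{1},\ldots,\tau_{k}\in\sigma$,
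\begin{equation}\label{loseq}
\{j<i:N_{\sigma}[\bar{g}]\models\varphi(j,(\bar{\tau}_{1})_{\bar{g}},\ldots,(\bar{\tau}_{k})_{\bar{g}})\}\in U\iff z\forces\varphi(i,\tau_{1},\ldots,\tau_{k}).
\end{equation}
Using $R_{1}$, we see that $U\in\cN$. It is coded by a real, via $\bar{h}$, so it is also in $N_{\sigma}[\gamma]$.

Suppose that $f\in\bar{W}$ and that $f(j)\in\bar{\sH}_{j}$ for all $j$. By normality, $f$ agrees on a set in $U$ with a function into some fixed $\bar{\sH}_{\beta}$, $\beta<i$. That function has a name $\bar{h}(n)\in\bar{X}$. By (\ref{loseq}),
\begin{equation}\label{valeq}
f^{*}=\val(z,n).
\end{equation}
Such an $n$ can be found in $\cN$, from $f$, $U$, $\bar{g}$ and $\bar{h}$. Applying this to each coordinate, we get a map $f\mapsto y_{f}$ in $\cN$, defined on $(\prod_{j}\bar{\sH}_{j}^{\omega})^{\bar{W}}$, such that $y_{f}\in\omega^{\omega}$ and
\[y_{f}^{z}=f^{*}.\]

\subsection{The Chang pair}

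The partial order $\bar{\bbC}^{U}$ is in both $\cN$ and $N_{\sigma}[\gamma]$, and $c$ enumerates it in ordertype $\varepsilon$. A name in $\cN$ for a collapse of $\varepsilon$ would be coded by a subset of $\varepsilon$, and so would be in $N_{\sigma}[\gamma]$. By (S3) there is no such name.

Let $K\in N$ be an $\cN$-generic filter for $\bar{\bbC}^{U}$, and let $Z=\cN[K]$. Then $\omega_{1}^{Z}=\varepsilon$, and the Woodin cardinal of $\cN$ is still Woodin in $Z$. Let $\cF$ be the set of $f\in(\prod_{j}\dom(\bar{k}_{j}))^{\bar{W}}$ such that $\langle\bar{k}_{j}(f(j))\rangle_{j}\in K$, and let
\[\cD=\{y_{f}:f\in\cF\},\qquad\cO=\{y_{\bar{o}_{\alpha}}:\alpha<\varepsilon\}.\]
These sets are in $Z$. We check that they form a Chang pair for the sections of $R_{2}$, $R_{3}$ and $R_{4}$ at $z$. The dense sets used below are definable from $U$ and members of $H(\varepsilon)^{\bar{W}}$, so $K$ meets them.

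Let $f,f'\in\cF$. By item (e) of Lemma \ref{codelem}, applied in $\bar{W}$ for each $j$, there is an $f''\in\cF$ such that $\bar{\pi}_{j}(f''(j))$ is below $\bar{\pi}_{j}(f(j))$ and $\bar{\pi}_{j}(f'(j))$ for a set of $j$ in $U$. By (\ref{loseq}), $R_{2}(z,y_{f''},y_{f})$ and $R_{2}(z,y_{f''},y_{f'})$ hold.

If $\alpha\neq\alpha'$, then $R_{3}(z,y_{\bar{o}_{\alpha}},y_{\bar{o}_{\alpha'}})$ holds, by (\ref{loseq}) and the choice of the functions $o_{\alpha}$. In particular, $\cO$ has size $\aleph_{1}$ in $Z$.

Finally, let $\alpha_{1},\ldots,\alpha_{k}<\varepsilon$. By item (d) of Lemma \ref{codelem}, there is an $f\in\cF$ such that, for each $j$, $\bar{\pi}_{j}(f(j))$ decides the value of the $j$th function at
\[\bigl(\bar{\rho}_{j}(\bar{o}_{\alpha_{1}}(j)),\ldots,\bar{\rho}_{j}(\bar{o}_{\alpha_{k}}(j))\bigr).\]
Let $v(j)<\bar{\eta}_{j}$ be this value. By (\ref{valeq}), $v^{*}=\val(z,n)$ for some $n$. So (\ref{loseq}) gives $R_{4}(z,y_{f},\langle y_{\bar{o}_{\alpha_{1}}},\ldots,y_{\bar{o}_{\alpha_{k}}}\rangle)$.

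Since $T_{h}$ and $z$ are in $Z$, the hypotheses of Theorem \ref{stretchthrm} are satisfied. Let $G'\subseteq\bbP_{0}$ be an $N$-generic filter containing $z$, and let $(\cD_{\infty},\cO_{\infty})\in N[G']$ be as in that theorem. Let $\bbE'$, $\pi'$, $\rho'$ and $\dot{F}'$ be the realizations of $\dot{\bbE}_{i}$, $\dot{\pi}_{i}$, $\dot{\rho}_{i}$ and $\dot{F}_{i}$ by $G'$. Since $z\leq p_{0}$, they satisfy items (a)--(c) of Lemma \ref{codelem} in $N[G']$.

By the definition of $R_{2}$, the set $\{\pi'(y^{z}):y\in\cD_{\infty}\}$ is directed. By (a), it has a lower bound $q\in\bbE'$. By the definition of $R_{3}$, the set $A=\{\rho'(y^{z}):y\in\cO_{\infty}\}$ has size $\aleph_{1}$. By the definition of $R_{4}$, $q$ forces that
\[\dot{F}'[A^{<\omega}]\subseteq\{\val(z,n):n<\omega\}.\]
This contradicts (c), and completes the proof of Theorem \ref{mainthrm}. \qed

\section{Further work}

Our proof does not identify the ordinal $j$. We do not know whether $\CC$ holds in $W$ itself. The corresponding argument would need Lemma \ref{treelem} for $\sH_{\omega}$ in place of $X$. Our proof of that lemma uses the fact that $X$ is closed under $\omega$-sequences, and $\sH_{\omega}$ is not. We also leave open the exact consistency strength of $\CC$, and whether it implies the consistency of a minimal Nairian model.

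\end{document}
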